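\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\eps{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title[Abreu's equation and the Bernstein problem]{Abreu's equation, coupled equations\\ and the Bernstein problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Abreu's equation is the condition of vanishing scalar curvature for a torus invariant K\"ahler metric, written in symplectic coordinates. The Bernstein problem asks whether its entire convex solutions must be quadratic, as they are in dimension two. We show that the answer is negative in every dimension $n\geq 15$. In the same dimensions we construct complete, scalar-flat K\"ahler metrics with a free isometric action of an $n$-torus which are not flat. Both constructions extend, in large dimension, to the affine maximal type equations with any exponent $\theta\geq 1$. The proofs resemble the approach of Schlitzer and Stoppa to scalar curvature coupled with a gauge field: a positivity condition bounds the coupling term, and this bound in turn preserves positivity.
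\end{abstract}
\maketitle

\section{Introduction}
Let $u$ be a smooth function on a convex domain $\Omega\subset\R^n$, with positive definite Hessian $(u_{ij})$ and inverse Hessian $(u^{ij})$. It defines a K\"ahler metric
\begin{equation}\label{metric}
g=u_{ij}\,dx_i\,dx_j+u^{ij}\,d\vartheta_i\,d\vartheta_j
\end{equation}
on $\Omega\times(\R^n/\Z^n)$. By a formula of Abreu \cite{abreu}, $g$ is scalar-flat precisely when $u$ solves \emph{Abreu's equation}
\begin{equation}\label{abreu}
\sum_{i,j}\frac{\partial^2u^{ij}}{\partial x_i\partial x_j}=0.
\end{equation}
Since the cofactor matrix of a Hessian is divergence free, this is the case $\theta=1$ of the \emph{affine maximal type equation}
\begin{equation}\label{amt}
u^{ij}w_{ij}=0,\qquad w=(\det D^2u)^{-\theta}.
\end{equation}
The exponent $\theta=\frac{n+1}{n+2}$ gives affine maximal hypersurfaces.

The \emph{Bernstein problem} asks whether a solution of \eqref{abreu} on $\Omega=\R^n$ must be a quadratic polynomial. A positive answer would extend the theorem of J\"orgens, Calabi and Pogorelov from Ricci-flat to scalar-flat metrics. The question is also asked under two other global assumptions: that the graph of $u$ is closed in $\R^{n+1}$ (\emph{Euclidean completeness}), or that the metric $u_{ij}dx_idx_j$ is complete (\emph{Calabi completeness}). Statements of this kind exclude interior blow-up limits in the study of toric extremal metrics, see Donaldson \cite{donaldson}. A general reference is \cite{book}.

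In dimension two the answer is positive. This is due to Trudinger and Wang \cite{TW} for affine maximal surfaces, and to Li and Jia \cite{LJ} for Abreu's equation; see also \cite{donaldson, zhou}. In higher dimensions, Jia and Li \cite{JL} proved that Calabi complete solutions of \eqref{abreu} are quadratic for $n\leq5$. The Bernstein property of \eqref{amt} also holds when $\theta$ is large compared with $n$ \cite{LJ, book}.

In the negative direction, Trudinger and Wang \cite{TW} found a singular affine maximal graph in dimension ten, and a smooth one is announced in \cite{openai}. Du \cite{du} constructed Euclidean complete counterexamples for $\frac12<\theta<\frac{n-1}{n}$. All these examples have $\theta<1$. As far as we know, no counterexample was available for Abreu's equation, or for any $\theta\geq1$, in any dimension.

\vskip.5cm
In the present paper we show that \eqref{abreu} has a nonquadratic entire solution for every $n\geq15$ (Theorem \ref{EntireThm}). A second solution is both Euclidean and Calabi complete (Theorem \ref{CompleteThm}). For each $\theta\geq1$ the same holds for \eqref{amt} in large dimension (Theorem \ref{ThetaThm}).

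The method has a parallel in the work of Schlitzer and Stoppa \cite{SS}. They couple the scalar curvature to a deformed Hermitian Yang-Mills connection, through a group of bundle automorphisms which also move the base. On abelian varieties they solve the resulting system in symplectic coordinates, using the estimates of Feng and Sz\'ekelyhidi \cite{FS}. Their argument is a closed loop. While the bundle curvature is semipositive, one equation confines the coupling term to a fixed interval. The other equation then controls the metric, and this control prevents the curvature from losing positivity.

We find such a loop inside \eqref{abreu} itself. We regard the K\"ahler manifold as a bundle over a curve, and impose symmetry under bundle automorphisms covering the dilations of the base. After a Legendre transform, \eqref{abreu} becomes a pair of coupled equations, for the fibre metric and for a coupling term (Proposition \ref{CoupledProp}). The loop closes when the fibres have dimension $14$ (Proposition \ref{AprioriProp}). The proofs are self-contained.

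\begin{rmk}
We do not settle the problem for entire solutions when $3\leq n\leq14$, or for Calabi complete solutions when $6\leq n\leq14$. We also do not produce a single example which is both entire and Calabi complete.
\end{rmk}

The precise statements and the necessary background are collected in Section \ref{BackSec}.

\section{Background and main results}\label{BackSec}
\subsection{Legendre duality}
Let $v(y)$ be the Legendre transform of $u(x)$, so that $x=\nabla v(y)$ and $u^{ij}(x)=v_{ij}(y)$. The gradient map identifies the Hessian metrics of $u$ and $v$. Set
\[
\Phi=\log\det D^2v .
\]
The $y_i$ are real parts of holomorphic coordinates for \eqref{metric}, and the Ricci form is a nonzero multiple of $\sqrt{-1}\partial\bar\partial\Phi$.

We have $\partial_{x_i}=v^{ij}\partial_{y_j}$ and $\partial_{y_j}v^{jl}=-v^{jl}\Phi_j$. So for any function $\varphi$,
\[
u^{ij}\partial_{x_i}\partial_{x_j}\varphi=\partial_{y_j}(v^{jl}\varphi_l)=v^{jl}(\varphi_{jl}-\Phi_j\varphi_l),
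\]
where the subscripts on the right denote $y$-derivatives. Taking $\varphi=w=e^{\theta\Phi}$, we see that \eqref{amt} is equivalent to
\begin{equation}\label{dual}
v^{ij}(\Phi_{ij}+\lambda\Phi_i\Phi_j)=0,\qquad\lambda=\theta-1.
\end{equation}
We assume $\lambda\geq0$ except in Remark \ref{DuRmk}. Abreu's equation is the case $\lambda=0$.

\subsection{Entire solutions}
Our main result is the following.
\begin{thm}\label{EntireThm}
There is a real analytic solution of Abreu's equation \eqref{abreu} on the whole of $\R^{15}=\R\times\R^{14}$, with positive definite Hessian, of the form
\[
u(t,\xi)=e^t\,h\big(e^{-3t/14}|\xi|\big),\qquad h(0)=1.
\]
Consequently \eqref{abreu} has nonquadratic entire solutions for all $n\geq15$.
\end{thm}

Feng and Sz\'ekelyhidi \cite{FS} solve Abreu's equation with a periodic right hand side among functions which are quadratic plus periodic. Theorem \ref{EntireThm} shows that there can be other entire solutions. This contrasts with the Liouville theorem of Caffarelli and Li \cite{CL} for the Monge-Amp\`ere equation.

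\subsection{Complete solutions}
The same construction shows that some restriction on the dimension is necessary in the theorem of Jia and Li \cite{JL}.
\begin{thm}\label{CompleteThm}
There is a real analytic solution of \eqref{abreu} on the half-space $(-\infty,0)\times\R^{14}$, with positive definite Hessian, of the form
\[
u(t,\xi)=-\log|t|+h\big(|t|^{-1/14}|\xi|\big),
\]
which is both Euclidean complete and Calabi complete. The K\"ahler metric \eqref{metric} is complete and scalar-flat, and it is not Ricci-flat. Solutions with these properties exist on a half-space of $\R^n$ for all $n\geq15$.
\end{thm}

\subsection{Larger exponents}
The Bernstein property for large $\theta$ is not uniform in the dimension.
\begin{thm}\label{ThetaThm}
For every $\theta\geq1$ there is an integer $n(\theta)$ such that, for all $n\geq n(\theta)$, equation \eqref{amt} has a nonquadratic entire solution, and also a nonquadratic solution which is both Euclidean and Calabi complete. Both are real analytic, with positive definite Hessian.
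\end{thm}
Theorems \ref{EntireThm}, \ref{CompleteThm} and \ref{ThetaThm} are proved in Section \ref{ProofSec}.

\subsection{The coupled equations}
Write $n=k+1$ and $y=(p,\eta)\in(0,\infty)\times\R^k$. Fix $a\in\{0,1\}$ and $0<\eps<\frac12$, and set
\[
\begin{array}{llll}
b=\eps,&B(p)=-\log p,&M=2+2k\eps,&\text{if }a=0,\\[2pt]
b=1-\eps,\quad&B(p)=p\log p-p,\quad&M=1+k(1-2\eps),\quad&\text{if }a=1.
\end{array}
\]
In both cases $B''=p^{a-2}$ and $M=2+2bk-a(k+1)>0$. We look for solutions of \eqref{dual} of the form
\begin{equation}\label{ansatz}
v(p,\eta)=B(p)+p^aG(\rho),\qquad\rho=p^{-b}|\eta|.
\end{equation}
The maps $(p,\eta)\mapsto(cp,c^bR\eta)$, for $c>0$ and $R\in O(k)$, form an extension of the dilations of the base by the fibre rotations. They multiply the Hessian metric of $v$ by $c^a$.

As in the momentum construction of Calabi and Hwang-Singer \cite{HS}, we take the Legendre variable $\tau=\rho G'(\rho)$ as the independent variable. The unknowns are two functions $q(\tau)$, $z(\tau)$. The first is the growth exponent $d\log\tau/d\log\rho$ of the fibre metric. The second is the coupling term $-\eta\cdot\nabla_\eta\Phi$. Define
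\begin{equation}\label{defs}
P=1+\eps(1-\eps)\tau,\qquad\kappa=(1-\eps)q-1,\qquad\delta=q-1+\eps\tau\kappa.
\end{equation}
The \emph{coupled equations} are
\begin{equation}\label{coupled}
\begin{cases}
q\tau P\,\dfrac{dq}{d\tau}=\mathcal A(\tau,q,z)\\[8pt]
q\tau P\,\dfrac{dz}{d\tau}=\mathcal B(\tau,q,z),
\end{cases}
\end{equation}
where
\begin{align*}
\mathcal A&=\delta\,(2k-kq-z)-\eps\tau q\kappa,\\
\mathcal B&=M(q-1)\tau-\big(k\delta-q+(a-b)\tau\big)z\\
&\qquad+\lambda\big(Pz^2-2M(a-b)\tau z+M^2(q-1)\tau\big).
\end{align*}

\begin{prop}\label{CoupledProp}
Let $(q,z)$ be a real analytic solution of \eqref{coupled} on $[0,\infty)$ with $q(0)=2$, $q\leq2$ and $\kappa>0$. Then there is a real analytic function $G\geq0$ of $\rho^2$, with $G=\frac12\rho^2+O(\rho^4)$, such that $\tau=\rho G'(\rho)$ is an increasing bijection of $[0,\infty)$ and $d\log\tau/d\log\rho=q$. The function \eqref{ansatz} is real analytic on $(0,\infty)\times\R^k$, has positive definite Hessian, and solves \eqref{dual}.
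\end{prop}

The proof is given in Section \ref{GroupSec}. We will see there that the horizontal part of the metric equals the base metric $B''dp^2$ multiplied by
\[
\frac{\delta}{q-1}=1+\frac{\eps\tau\kappa}{q-1}.
\]
The last term is the contribution of the curvature of the fibration. So the condition $\kappa>0$ plays the role which positivity of the bundle curvature has in \cite{SS}.

\subsection{A priori estimates}
Given $z_*>0$, put
\[
q_*=\frac{2k-z_*}{k+1}<2,
\]
and consider the affine function of $q$
\begin{align*}
\Gamma(q)&=M(1+\lambda M)(q-1)-\big(k\eps\kappa+a-b\big)z_*\\
&\qquad+\lambda z_*\big(\eps(1-\eps)z_*-2M(a-b)\big).
\end{align*}

\begin{prop}\label{AprioriProp}
Suppose that
\begin{enumerate}
\item[(i)] $(1-\eps)q_*>1$,
\item[(ii)] $\lambda z_*<(k-1)q_*-k$,
\item[(iii)] $\Gamma(q)\leq0$ for $q_*\leq q\leq2$.
\end{enumerate}
Then \eqref{coupled} has a real analytic solution on $[0,\infty)$, with $(q,z)=(2,0)$ at $\tau=0$, such that
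\[
q_*<q<2,\qquad0<z<z_*\qquad\text{for all }\tau>0.
\]
\end{prop}
Proposition \ref{AprioriProp} is proved in Section \ref{AprioriSec}. The solution near $\tau=0$ is obtained in the Appendix, from the linearised equations.

\begin{rmk}\label{DuRmk}
The second equation in \eqref{coupled} admits the solution $z\equiv0$ only when $1+\lambda M=0$, that is $M=1/(1-\theta)$. For $a=1$ and $z_*=0$, the conditions $\eps>0$ and (i) read $2<M<k+1$. This is exactly the range $\frac12<\theta<\frac{n-1}{n}$ of Du \cite{du}. For $\theta\geq1$ the equations cannot be decoupled in this way, and the coupling term has to be estimated.
\end{rmk}

\section{Extended symmetry group and scalar curvature}\label{GroupSec}
In this Section we prove Proposition \ref{CoupledProp}. First we recover $G$. Define
\[
\rho^2=\tau\exp\int_0^\tau\Big(\frac{2}{q(s)}-1\Big)\frac{ds}{s}.
\]
The integrand is nonnegative, and it is analytic at $s=0$ because $q(0)=2$. So $\rho^2$ is an analytic function of $\tau\in[0,\infty)$, with positive derivative, equal to $1$ at the origin, and $\rho^2\geq\tau$. Its inverse $\tau=T(\rho^2)$ is analytic on $[0,\infty)$ and satisfies $d\log\tau/d\log\rho=q$. We set
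\[
G(\rho)=\int_0^\rho T(s^2)\,\frac{ds}{s}.
\]
This is an analytic function of $\rho^2$, so $v$ is analytic on the whole half-space. On the axis $\eta=0$ its Hessian is $\operatorname{diag}(p^{a-2},p^{a-2b},\dots,p^{a-2b})$, which is positive definite.

We now work away from the axis, with the vector fields
\[
Z=p\,\partial_p,\qquad Y=\eta\cdot\nabla_\eta.
\]
Complete them to a frame by $k-1$ orthogonal vectors of length $|\eta|$, tangent to the spheres in $\R^k$. In this frame, the Hessian of a function $\varphi(p,|\eta|)$ consists of the two blocks
\begin{equation}\label{blocks}
\begin{pmatrix}(Z^2-Z)\varphi&ZY\varphi\\ZY\varphi&(Y^2-Y)\varphi\end{pmatrix},\qquad(Y\varphi)\,I_{k-1}.
\end{equation}
Write a dot for $\rho\frac{d}{d\rho}=q\tau\frac{d}{d\tau}$. On functions of $\rho$, the field $Y$ acts as the dot, and $Z$ as $-b$ times the dot. We have $\dot G=\tau$, $\dot\tau=q\tau$ and $a^2=a$. Hence the blocks of $v$ are $p^aH$ and $p^a\tau I_{k-1}$, where
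\[
H_{00}=1+b\tau(bq+1-2a),\qquad H_{01}=\tau(a-bq),\qquad H_{11}=\tau(q-1).
\]
For both values of $a$ we have $b(1-b)=\eps(1-\eps)$ and $b-2ab+a=\eps$. Expanding, we obtain
\begin{equation}\label{identities}
\begin{aligned}
H_{00}H_{11}-H_{01}^2&=\tau\delta,\\
b^2H_{11}+2bH_{01}+H_{00}&=P,\\
bH_{11}+H_{01}&=(a-b)\tau,\\
bH_{11}-H_{00}&=\delta-q+(a-b)\tau.
\end{aligned}
\end{equation}

The condition $\kappa>0$ gives $q>1$ and $\delta>0$. So $H_{11}$ and $\det H$ are positive, and $D^2v>0$. The Schur complement of $H_{11}$ is $\delta/(q-1)$, as stated in Section \ref{BackSec}. Moreover
\begin{equation}\label{det}
\det D^2v=p^{a(k+1)-2}|\eta|^{-2k}\tau^k\delta=p^{-M}\rho^{-2k}\tau^k\delta.
\end{equation}

By \eqref{defs} we have $\delta=qP-1-\eps\tau$, and so $\dot\delta=P\dot q+\eps\tau q\kappa$. The first equation in \eqref{coupled}, namely $P\dot q=\mathcal A$, therefore says that $\dot\delta/\delta=2k-kq-z$. Together with \eqref{det} this gives
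\[
Y\Phi=-z,\qquad Z\Phi=bz-M.
\]
By \eqref{blocks}, the Hessian of $\Phi$ has blocks
\[
\begin{pmatrix}M-bz-b^2\dot z&b\dot z\\b\dot z&z-\dot z\end{pmatrix},\qquad-z\,I_{k-1}.
\]
We contract with the inverse Hessian of $v$ and use \eqref{identities}:
\begin{align*}
p^a\tau\delta\,v^{ij}\Phi_{ij}
&=H_{11}(M-bz-b^2\dot z)-2bH_{01}\dot z+H_{00}(z-\dot z)-(k-1)\delta z\\
&=-P\dot z+M(q-1)\tau-\big(k\delta-q+(a-b)\tau\big)z.
\end{align*}
In the same way,
\begin{align*}
p^a\tau\delta\,v^{ij}\Phi_i\Phi_j
&=H_{11}(bz-M)^2+2H_{01}(bz-M)z+H_{00}z^2\\
&=Pz^2-2M(a-b)\tau z+M^2(q-1)\tau.
\end{align*}
Adding these, we find
\[
p^a\tau\delta\,v^{ij}(\Phi_{ij}+\lambda\Phi_i\Phi_j)=\mathcal B-P\dot z,
\]
which vanishes by the second equation in \eqref{coupled}. So \eqref{dual} holds away from the axis, and by continuity everywhere. Proposition \ref{CoupledProp} follows.

\section{A priori estimates and Proposition \ref{AprioriProp}}\label{AprioriSec}
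Throughout this Section we assume (i), (ii), (iii). By (i), for $q_*\leq q\leq2$ and $\tau\geq0$ we have $\kappa>0$, $q>1$ and $\delta>0$. Also, (ii) and $q_*<2$ imply $k>2$.

The first step shows that positivity confines the coupling term.
\begin{lem}\label{CouplingLem}
If $\tau>0$ and $q_*\leq q\leq2$, then $\mathcal B(\tau,q,0)>0$ and $\mathcal B(\tau,q,z_*)<0$.
\end{lem}
\begin{proof}
We have $\mathcal B(\tau,q,0)=M(1+\lambda M)(q-1)\tau>0$. Next, insert \eqref{defs} into $\mathcal B$ and collect the terms in $\tau$. This gives
\[
\mathcal B(\tau,q,z_*)=z_*\big(\lambda z_*-(k-1)q+k\big)+\tau\,\Gamma(q).
\]
The first term is negative by (ii), and the second is nonpositive by (iii).
\end{proof}

The second step shows that the bound on the coupling term preserves positivity.
\begin{lem}\label{PositivityLem}
If $\tau>0$ and $0\leq z\leq z_*$, then $\mathcal A(\tau,q_*,z)>0$ and $\mathcal A(\tau,2,z)<0$.
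\end{lem}
\begin{proof}
By the definition of $\delta$,
\[
\mathcal A=(q-1)(2k-kq-z)+\eps\tau\kappa\,\big(2k-(k+1)q-z\big).
\]
Since $2k-(k+1)q_*=z_*$, we obtain
\[
\mathcal A(\tau,q_*,z)=(q_*-1)(q_*+z_*-z)+\eps\tau\kappa\,(z_*-z)>0.
\]
On the other hand $\mathcal A(\tau,2,z)=-\delta z-2\eps(1-2\eps)\tau<0$.
\end{proof}

We can now prove Proposition \ref{AprioriProp}. By Lemma \ref{LocalLem} in the Appendix, there is an analytic solution near $\tau=0$, starting at $(2,0)$, with $q'(0)<0$ and $z'(0)>0$. For small $\tau>0$ it lies in the open rectangle
\[
\mathcal R=(q_*,2)\times(0,z_*).
\]
Suppose that it reaches $\partial\mathcal R$ at a first time $\tau_1>0$. If $z(\tau_1)=z_*$ then $z'(\tau_1)\geq0$, and if $z(\tau_1)=0$ then $z'(\tau_1)\leq0$. As $q\tau P>0$, both cases contradict Lemma \ref{CouplingLem}. In the same way, Lemma \ref{PositivityLem} excludes $q(\tau_1)=q_*$ and $q(\tau_1)=2$.

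So the solution stays in $\mathcal R$ for as long as it exists. The system \eqref{coupled} is regular and analytic on a neighbourhood of $(0,\infty)\times\overline{\mathcal R}$. Hence the solution extends analytically to all $\tau>0$, and Proposition \ref{AprioriProp} follows.

\section{Proof of Theorems \ref{EntireThm}, \ref{CompleteThm} and \ref{ThetaThm}}\label{ProofSec}
Suppose that (i), (ii), (iii) hold. Propositions \ref{CoupledProp} and \ref{AprioriProp} then provide a solution $v$ of \eqref{dual}. Since $D^2v>0$ on a convex domain, $\nabla v$ is an analytic diffeomorphism onto its image. On this image the Legendre transform $u(t,\xi)$ is analytic, has positive definite Hessian, and solves \eqref{amt}. We first determine the image.

\begin{lem}\label{DomainLem}
If $a=1$, then $u$ is defined on the whole of $\R^{k+1}$ and has the form $e^th(e^{-\eps t}|\xi|)$, with $h(0)=1$. If $a=0$, then $u$ is defined on $\{t<0\}$, has the form $-\log|t|+h(|t|^{-\eps}|\xi|)$, and is Euclidean complete.
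\end{lem}
\begin{proof}
As $q>q_*$, we have $\tau(\rho)\geq\tau(1)\rho^{q_*}$ for $\rho\geq1$. So there are constants $c,C>0$ with $G(\rho)\geq2c\rho^{q_*}-C$ for all $\rho\geq0$. Fix $(t,\xi)$ and set
\[
\Psi(p,\eta)=v(p,\eta)-tp-\xi\cdot\eta.
\]
Young's inequality gives
\[
|\xi||\eta|\leq c\,p^{a-bq_*}|\eta|^{q_*}+C_\xi\,p^{\mu},\qquad\mu=\frac{bq_*-a}{q_*-1}.
\]
Condition (i) shows that $0<\mu<1$, for both values of $a$. Thus
\begin{equation}\label{lower}
\Psi\geq\ell(p)+c\,p^{a-bq_*}|\eta|^{q_*},\qquad\ell(p)=B(p)-tp-Cp^a-C_\xi\,p^\mu.
\end{equation}

Let $a=1$. Then $\ell(p)\to0$ as $p\to0$, and $\ell(p)\to+\infty$ as $p\to\infty$. On the other hand $\Psi(e^t,0)=-e^t<0$. By \eqref{lower}, the nonempty set $\{\Psi\leq-e^t\}$ is a compact subset of the open half-space. So $\Psi$ attains its minimum, at a point where $\nabla v=(t,\xi)$. This proves that $\nabla v$ is onto $\R^{k+1}$.

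For $\xi=0$ the minimum point is $(e^t,0)$, so $u(t,0)=e^t$. For $s>0$, the identity $v(sp,s^b\eta)=s\,v(p,\eta)+sp\log s$ gives
\[
u(t,\xi)=s\,u(t-\log s,\,s^{-\eps}\xi).
\]
Choosing $s=e^t$ and using rotational invariance, we obtain the stated form.

Let $a=0$. Then $\partial_pv=-(1+\eps\tau)/p<0$, so the image of $\nabla v$ lies in $\{t<0\}$. If $t<0$, then $\ell(p)\to+\infty$ as $p\to0$ and as $p\to\infty$, so $\Psi$ again attains its minimum. Hence the image is exactly $\{t<0\}$. The stated form follows from $v(sp,s^b\eta)=v(p,\eta)-\log s$. Finally
\[
u(t,\xi)\geq\sup_{p>0}\big(tp-v(p,0)\big)=-1-\log|t|.
\]
So $u\to+\infty$ at the boundary of the half-space, and the graph of $u$ is closed.
\end{proof}

\begin{lem}\label{CompleteLem}
If $a=0$, then $u$ is Calabi complete, and the K\"ahler metric \eqref{metric} is complete and not Ricci-flat.
\end{lem}
\begin{proof}
We compute norms in the Hessian metric of $v$, away from the axis. By \eqref{identities},
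\[
|d\log p|^2=\frac{H_{11}}{\tau\delta}=\frac{q-1}{\delta}\leq1,\qquad|d\log\rho|^2=\frac{P}{\tau\delta}.
\]
Let $\kappa_*=(1-\eps)q_*-1>0$. Since $q-1\geq\kappa\geq\kappa_*$, we have $\delta\geq\kappa_*(1+\eps\tau)\geq\kappa_*P$. It follows that
\[
|d\tau|^2=\frac{q^2\tau P}{\delta}\leq\frac{4\tau}{\kappa_*}.
\]
So the smooth functions $\log p$ and $\sqrt{1+\tau}$ have bounded gradient, and by continuity this also holds on the axis. Together they define a proper map from $(0,\infty)\times\R^k$ to $\R^2$. Hence closed bounded sets are compact, and the Hessian metric is complete.

The metric \eqref{metric} is a Riemannian submersion over the Hessian metric with compact fibres, so it is complete as well. By \eqref{det}, on the axis we have $\Phi=-M\log p$. Thus $\partial_p^2\Phi=M/p^2\neq0$ there, and the Ricci form does not vanish.
\end{proof}

Adding $\frac12|x'|^2$ in new variables $x'$ preserves \eqref{amt}. It also preserves being entire, being complete in either sense, and being nonquadratic or not Ricci-flat. So it only remains to verify (i), (ii), (iii) in one dimension for each statement.

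\begin{proof}[Proof of Theorem \ref{EntireThm}]
Take
\[
\lambda=0,\qquad k=14,\qquad z_*=7,\qquad a=1,\qquad\eps=\tfrac{3}{14}.
\]
Then $q_*=\frac75$, $M=9$ and $a-b=\frac3{14}$. We have $(1-\eps)q_*=\frac{11}{10}>1$ and $(k-1)q_*-k=\frac{21}{5}>0$, which are (i) and (ii). Finally $k\eps\kappa+a-b=\frac{33q-39}{14}$, so
\[
\Gamma(q)=9(q-1)-\frac{33q-39}{2}=-\frac{15}{2}\Big(q-\frac75\Big).
\]
This gives (iii). Lemma \ref{DomainLem} provides the entire solution, which is not quadratic because $u(t,0)=e^t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CompleteThm}]
Keep $\lambda=0$, $k=14$, $z_*=7$, and take $a=0$, $\eps=\frac1{14}$. Now $M=4$ and $a-b=-\frac1{14}$. We have $(1-\eps)q_*=\frac{13}{10}>1$, and (ii) is unchanged. Moreover $k\eps\kappa+a-b=\frac{13q-15}{14}$, so
\[
\Gamma(q)=4(q-1)-\frac{13q-15}{2}=-\frac52\Big(q-\frac75\Big).
\]
The result follows from Lemmas \ref{DomainLem} and \ref{CompleteLem}.
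\end{proof}

\begin{proof}[Proof of Theorem \ref{ThetaThm}]
Fix $\lambda\geq0$ and $z_*=16\lambda+5$, and let $k\to\infty$. Then $q_*\to2$ and $k(2-q_*)\to z_*+2$. In particular (ii) holds for large $k$.

For the complete solution take $a=0$ and $\eps=1/k$, so that $M=4$. Then (i) holds for large $k$. Uniformly for $q\in[q_*,2]$, we have
\[
\Gamma(q)\to4(1+4\lambda)-z_*=-1.
\]

For the entire solution take $a=1$, fix $M=4+\frac{z_*}{2}$, and set $\eps=\frac12-\frac{M-1}{2k}$. This agrees with the definition of $M$, and $0<\eps<\frac12$ for large $k$. We compute
\[
k\big((1-\eps)q_*-1\big)=\frac k2(q_*-2)+\frac{M-1}{2}\,q_*\ \longrightarrow\ -\frac{z_*+2}{2}+M-1=2.
\]
So (i) holds for large $k$. On $[q_*,2]$ we have $q-1\leq1$, and $\kappa$ is increasing in $q$. Since $a-b=\eps\to\frac12$, we obtain
\begin{align*}
\limsup_{k\to\infty}\ \max_{[q_*,2]}\Gamma
&\leq M(1+\lambda M)-\frac32z_*+\lambda z_*\Big(\frac{z_*}{4}-M\Big)\\
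&=M-\frac32z_*+\lambda\Big(M-\frac{z_*}{2}\Big)^2=4-z_*+16\lambda=-1.
\end{align*}
In both cases (iii) holds for large $k$, and we conclude by Lemmas \ref{DomainLem} and \ref{CompleteLem}.
\end{proof}

\begin{rmk}
In the proofs of Theorems \ref{EntireThm} and \ref{CompleteThm}, the coefficients of $\tau$ in $\mathcal A$ and $\mathcal B$ both vanish at the corner $(q,z)=(\frac75,7)$. This corner corresponds to the homogeneous function $v=p^{-1/10}|\eta|^{7/5}$. Its Legendre transform is a multiple of
\[
|t|^{-1/3}|\xi|^{14/3},
\]
a solution of \eqref{abreu} in dimension $15$ away from the axis. It is the analogue for Abreu's equation of the singular example of Trudinger and Wang \cite{TW}. The idea of obtaining smooth counterexamples by desingularising a symmetric homogeneous solution goes back to Bombieri, De Giorgi and Giusti \cite{BDG}.
\end{rmk}

\appendix
\section{Linearised equations}
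The system \eqref{coupled} is singular at $\tau=0$. We need the following instance of the classical theorem of Briot and Bouquet, and we include its proof.

\begin{lem}\label{LocalLem}
Let $k\geq2$. Then \eqref{coupled} has an analytic solution near $\tau=0$ with $(q,z)(0)=(2,0)$. It satisfies
\[
z'(0)=\frac{M(1+\lambda M)}{k}>0,\qquad q'(0)=-\frac{z'(0)+2\eps(1-2\eps)}{k+2}<0.
\]
\end{lem}
\begin{proof}
Put $W=(q-2,z)$. At $(\tau,W)=(0,0)$ we have $\mathcal A=\mathcal B=0$, $\delta=1$ and $qP=2$. Dividing by $qP$ and expanding, we can write \eqref{coupled} as
\[
\tau W'=\Lambda W+\tau\,\mathbf c+N(\tau,W),
\]
where $N$ is a convergent power series with terms of degree at least two, and
\[
\Lambda=-\frac12\begin{pmatrix}k&1\\0&k-2\end{pmatrix},\qquad
\mathbf c=\frac12\begin{pmatrix}-2\eps(1-2\eps)\\M(1+\lambda M)\end{pmatrix}.
\]
The eigenvalues of $\Lambda$ are nonpositive. So the matrices $(j-\Lambda)^{-1}$, for integers $j\geq1$, are bounded by a constant $C_0$.

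Consider the Banach space of real power series $W=\sum_{j\geq1}W_j\tau^j$, with norm $\sum_j|W_j|R^j$. The operator $\tau\frac{d}{d\tau}-\Lambda$ has an inverse $S$ on this space, of norm at most $C_0$. The norm is submultiplicative on scalar series. Hence, on the ball of radius $2C_0|\mathbf c|R$, the map $W\mapsto N(\tau,W)$ has size $O(R^2)$ and Lipschitz constant $O(R)$. For small $R$, the map
\[
W\mapsto S\big(\tau\,\mathbf c+N(\tau,W)\big)
\]
is therefore a contraction of this ball. Its fixed point is the required solution. The first coefficient satisfies $(1-\Lambda)W_1=\mathbf c$, which gives the stated derivatives.
\end{proof}

\begin{thebibliography}{99}
\bibitem{abreu} M. Abreu, \emph{K\"ahler geometry of toric varieties and extremal metrics}, Internat. J. Math. 9 (1998).
\bibitem{BDG} E. Bombieri, E. De Giorgi and E. Giusti, \emph{Minimal cones and the Bernstein problem}, Invent. Math. 7 (1969).
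\bibitem{CL} L. Caffarelli and Y. Y. Li, \emph{A Liouville theorem for solutions of the Monge-Amp\`ere equation with periodic data}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 21 (2004).
\bibitem{donaldson} S. K. Donaldson, \emph{Extremal metrics on toric surfaces: a continuity method}, J. Differential Geom. 79 (2008).
\bibitem{du} S.-Z. Du, \emph{Bernstein problem of affine maximal type hypersurfaces on dimension $N\geq3$}, J. Differential Equations 269 (2020).
\bibitem{FS} R. Feng and G. Sz\'ekelyhidi, \emph{Periodic solutions of Abreu's equation}, Math. Res. Lett. 18 (2011).
\bibitem{HS} A. D. Hwang and M. A. Singer, \emph{A momentum construction for circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. 354 (2002).
\bibitem{JL} F. Jia and A.-M. Li, \emph{Complete affine K\"ahler manifolds}, preprint.
\bibitem{LJ} A.-M. Li and F. Jia, \emph{A Bernstein property of some fourth order partial differential equations}, Results Math. 56 (2009).
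\bibitem{book} A.-M. Li, R. Xu, U. Simon and F. Jia, \emph{Affine Bernstein problems and Monge-Amp\`ere equations}, World Scientific, 2010.
\bibitem{openai} OpenAI, preprint on a smooth nonquadratic affine maximal graph in dimension ten, 2026, github.com/openai/math.
\bibitem{SS} E. Schlitzer and J. Stoppa, \emph{Deformed Hermitian Yang-Mills connections, extended gauge group and scalar curvature}, arXiv:1911.10852.
\bibitem{TW} N. S. Trudinger and X.-J. Wang, \emph{The Bernstein problem for affine maximal hypersurfaces}, Invent. Math. 140 (2000).
\bibitem{zhou} B. Zhou, \emph{The Bernstein theorem for a class of fourth order equations}, Calc. Var. Partial Differential Equations 43 (2012).
\end{thebibliography}
\end{document}
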